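\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\AS}{\operatorname{AS}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Sharp Thresholds Imply Sharp Circuit Lower Bounds]{Sharp Thresholds Imply Sharp Circuit Lower Bounds:\\ from sparse thresholds to Parity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gamarnik, Mossel and Zadik proved that a Boolean function with a sharp threshold needs large circuits of bounded depth. We determine how large, including the leading constant in the exponent. For every fixed depth $d\ge2$ we prove the following.
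\begin{itemize}
\item[(a)] (Sparse thresholds) Let $p_c,\epsilon\to0$. The smallest depth-$d$ circuit whose acceptance probability changes by $\delta$ between the biases $(1\pm\epsilon)p_c$ has size $\exp\big((1+o(1))(\Gamma(\delta)/2\epsilon)^{1/(d-1)}\big)$, for an explicit function $\Gamma$. A symmetric statement holds as $p_c\to1$.
\item[(b)] (Arbitrary thresholds) At every $p_c$ we find the leading constant for monotone circuits. For general circuits we find it up to a factor $\ln2$.
\item[(c)] (Parity) The largest average sensitivity of a depth-$d$ circuit of size $s$ is $(1+o(1))(\log_2s)^{d-1}$. Hence the depth-$d$ complexity of Parity is $2^{(1+o(1))n^{1/(d-1)}}$. To our knowledge this was known only for $d\le3$.
\end{itemize}
The proof applies a weighted satisfiability coding lemma once at each layer of the circuit. The switching lemma is used only for error terms.
\end{abstract}

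\maketitle

\section{Introduction}

Let $f:\{0,1\}^N\to\{0,1\}$, and write $\E_pf$ for its mean when the input bits are independent with bias $p$. For many natural functions, $\E_pf$ changes by a constant $\delta$ while $p$ crosses a short window $[(1-\epsilon)p_c,(1+\epsilon)p_c]$. A circuit that approximates $f$ at both ends of the window must reproduce this jump. A limit on the thresholds of small circuits is therefore an average-case lower bound for all such functions at once.

Developing a suggestion of Kalai and Safra \cite{KS}, Gamarnik, Mossel and Zadik \cite{GMZ} proved such a limit at an arbitrary location $p_c$. With $\beta=\min\{p_c,1-p_c\}$, their main theorem says that, under mild conditions and unless the depth $d$ is large, the size $s$ of the circuit satisfies
\begin{equation}\label{eq:GMZ}
\ln s\ \ge\ c\left(\frac{\delta(1-p_c)}{\epsilon\log(1/\beta)}\right)^{1/(d+3)}-O(1).
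\end{equation}
Their applications are to random 2-SAT, linear-size cliques and planted clique. In all three, $p_c$ tends to $0$ or $1$.

Known tools give more than \eqref{eq:GMZ}. At $p_c=1/2$ the question is the \emph{coin problem} \cite{SV,CGR,LSSTV}. There, Boppana's bound on average sensitivity \cite{Bop} and the constructions of O'Donnell and Wimmer \cite{OW} and Amano \cite{Am09} show that the optimal size is $\exp(\Theta(\epsilon^{-1/(d-1)}))$ for fixed $d$ and $\delta$. The same order holds when parity gates are allowed \cite{LSSTV}. A routine subsampling carries Boppana's bound to every $p_c$; see Remark~\ref{rem:baseline}. So the existing methods determine $\ln s$ up to a constant factor, that is, they determine the size up to a polynomial. Our main result removes this factor.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
Fix $d\ge2$ and $\delta\in(0,1)$, and let $p_c,\epsilon\to0$. The least size $s$ of a depth-$d$ circuit with a jump of $\delta$ across the window $(1\pm\epsilon)p_c$ satisfies
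\[
\ln s=(1+o(1))\left(\frac{\Gamma(\delta)}{2\epsilon}\right)^{1/(d-1)},\qquad
\Gamma(\delta)=\min_{0<\xi<1-\delta}\ \ln\frac{\ln\xi}{\ln(\xi+\delta)}.
\]
\end{theorem}

The extremal circuits are monotone, so negations give no first-order advantage at a sparse threshold. When $p_c$ stays away from $0$ and $1$, we obtain the exact constant for monotone circuits, and we lose a factor $\ln2$ for general ones.

\subsection{The constant in the Parity lower bound}

H\aa stad \cite{Has} proved that depth-$d$ circuits for Parity on $n$ bits have size $2^{\Omega(n^{1/(d-1)})}$. The standard construction has size $2^{(1+o(1))n^{1/(d-1)}}$. Paturi, Pudl\'ak and Zane \cite{PPZ} closed the gap at depth three. For average sensitivity, Amano \cite{Am11} and Scheder and Tan \cite{ST} found the sharp bounds at depth two, and the latter paper also treats monotone formulas.

The ideas of \cite{PPZ} have since been carried to greater depth by top-down arguments \cite{MW,GRSS,Kor}. The strongest of these, due to Korten \cite{Kor}, gives $\exp(\epsilon_dn^{1/(d-1)})$ for some $\epsilon_d>0$. We know of no earlier result with the correct constant at any depth $d\ge4$. The inequality behind our main theorem supplies it.

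\begin{theorem}[Informal version of Theorem~\ref{thm:AS} and Corollary~\ref{cor:parity}]
For fixed $d$, a depth-$d$ circuit of size $s$ has average sensitivity at most $(1+o(1))(\log_2s)^{d-1}$. The depth-$d$ complexity of Parity is $2^{(1+o(1))n^{1/(d-1)}}$.
\end{theorem}

\subsection{The method and its sources}

Fix an input at which an AND gate is true, and free the coordinates one at a time at random moments. The \emph{lifetime} of the gate is the expected time for which it stays true on the whole resulting subcube. We show that, at a typical input, the reciprocal lifetime grows by a factor of at most $(1+o(1))\ln s$ per layer.

The reason is that a long-lived input to a gate can replace a short clause in the coding lemma of \cite{PPZ}. This gives an exponential tail bound for the rate at which the gate dies. A union bound over $s$ gates then costs $\ln s$. We free zeros and ones at different rates, and the pair of rates changes from layer to layer by an explicit map $\Psi$. Its two regimes produce $\log_2s$ for Parity and $\ln s$ for sparse thresholds.

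Several ingredients come from earlier work. Lemma~\ref{lem:coding} is a weighted form of the coding lemma of \cite{PPZ}, whose use for sensitivity is due to \cite{Am11,ST}. Rossman \cite{Ros} analysed random restrictions as a process in continuous time. Asking whether a random subcube through a point meets a given set is central to \cite{GRSS,Kor}. Our upper bound is the amplification scheme of \cite{Val,OW,Am09}, with gates shared as in Rossman and Srinivasan \cite{RS} and with the constants tracked. The new step is the recursion for lifetimes, Lemma~\ref{lem:layer}, which loses no constant factor.

\subsection{Notation}

Circuits consist of AND and OR gates of unbounded fan-in and read literals. The size is the number of gates. A circuit is monotone if it reads no negated literal. We write $q=1-p$, and $\P_p$ for the product measure of bias $p$. The point $x^{\oplus i}$ is $x$ with bit $i$ flipped, and $x^{i\to b}$ is $x$ with bit $i$ set to $b$. For $R\subseteq[N]$, let $Q(x,R)$ be the subcube of points that agree with $x$ outside $R$. Put
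\[
I_p^{\pm}(f)=pq\sum_i\P_p\big(f(x^{i\to1})-f(x^{i\to0})=\pm1\big),\qquad I_p=I_p^++I_p^-.
\]
The average sensitivity is $\AS(f)=4I_{1/2}(f)$. With $\theta=\ln(p/q)$, the Margulis--Russo formula gives
\begin{equation}\label{eq:russo}
\Big|\frac{d}{d\theta}\E_pf\Big|=|I_p^+(f)-I_p^-(f)|\le I_p(f).
\end{equation}
Finally, $\phi(m)=m\ln(1/m)$, with $\phi(0)=0$.

\section{Main Result}

\begin{definition}
A function $f$ has a \emph{$(p_c,\epsilon,\delta)$-threshold} if $|\E_{p_+}f-\E_{p_-}f|\ge\delta$, where $p_\pm=(1\pm\epsilon)p_c\in(0,1)$. Let $S_d=S_d(p_c,\epsilon,\delta)$ be the least size of a circuit of depth at most $d$, on any number of inputs, that has such a threshold. Let $S_d^{\mathrm{mon}}$ be the same minimum over monotone circuits.
\end{definition}

We write $\Delta$ for the length of the window in the variable $\theta$. If $\epsilon=o(1-p_c)$, then
\begin{equation}\label{eq:Delta}
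\Delta=\ln\frac{p_+(1-p_-)}{p_-(1-p_+)}=(1+o(1))\frac{2\epsilon}{1-p_c}.
\end{equation}

Two constants enter the answer. The first depends on the location:
\[
\kappa(p)=\min\Big\{\frac{\ln(1/q)}p,\ \frac{\ln(1/p)}q\Big\}\in[1,2\ln2].
\]
The first term is the smaller one when $p\le1/2$, and $\kappa(p)\to1$ as $p\to0$ or $p\to1$.

The second depends on the jump. Since $\phi$ is strictly concave and vanishes at $0$ and $1$, it has a unique superlevel set $J_\delta=[\xi,\xi+\delta]\subset(0,1)$ of length $\delta$. Put
\[
\Gamma(\delta)=\int_{J_\delta}\frac{dm}{\phi(m)}=\ln\frac{\ln\xi}{\ln(\xi+\delta)}.
\]
No other interval of length $\delta$ gives a smaller integral, so this agrees with the formula in the introduction. We have $\Gamma(\delta)\ge e\delta$, with asymptotic equality as $\delta\to0$, and $\Gamma(\delta)\to\infty$ as $\delta\to1$.

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and $\delta\in(0,1)$. Let $p_c$ and $\epsilon$ vary along a sequence with $\epsilon=o(1-p_c)$, and put
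\[
\Lambda=\left(\frac{\kappa(p_c)\,\Gamma(\delta)\,(1-p_c)}{2\epsilon}\right)^{1/(d-1)}.
\]
\begin{itemize}
\item[(a)] If $\min\{p_c,1-p_c\}\to0$, then $\ln S_d=(1+o(1))\Lambda$.
\item[(b)] For arbitrary $p_c$, we have $\ln S_d^{\mathrm{mon}}=(1+o(1))\Lambda$.
\item[(c)] For arbitrary $p_c$, we have $(\ln2-o(1))\Lambda\le\ln S_d\le(1+o(1))\Lambda$.
\end{itemize}
The three lower bounds also hold when $\delta$ varies in $(0,\delta_0]$ for a fixed $\delta_0<1$, provided that $\Lambda\to\infty$.
\end{theorem}

\begin{remark}[What earlier methods give]\label{rem:baseline}
Boppana \cite{Bop} proved that $\AS(\cC)\le(c_0\log_2s)^{d-1}$ for all $d,s\ge2$, with $c_0$ absolute. Draw $x\sim\P_p$, and free each $0$ with probability $p$ and each $1$ with probability $q$. Given the restriction, the freed bits are uniform. The expected number of freed coordinates at which $\cC$ is sensitive at $x$ is $2I_p(\cC)$. Hence $2I_p(\cC)\le(c_0\log_2s)^{d-1}$, and \eqref{eq:russo} gives
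\[
\log_2S_d\ge c_0^{-1}(2\delta/\Delta)^{1/(d-1)}.
\]
This already implies \eqref{eq:GMZ} at every depth, growing or not. We do not claim it as new, and it is the benchmark that Theorem~\ref{thm:main} improves.
\end{remark}

The lower bounds come from the following inequality.

\begin{theorem}\label{thm:inf}
Fix $d\ge2$ and $\eta>0$. There are $c,\beta_0,s_0>0$ such that the following holds for all $s\ge s_0$ and $p\in(0,1)$. Let $\cC$ have depth at most $d$ and size at most $s$. Let $\mu=\E_p\cC$ if the output gate is an AND, and $\mu=1-\E_p\cC$ if it is an OR. Then
\[
I_p(\cC)\le\frac{1+\eta}{\kappa_*}\,\phi(\mu)\,(\ln s)^{d-1}+s^{-c}.
\]
Here $\kappa_*=\kappa(p)$ if $\cC$ is monotone or $\min\{p,q\}\le\beta_0$, and $\kappa_*=\kappa(p)(\ln2)^{d-1}$ otherwise.
\end{theorem}

Under the uniform measure we also get the best bound that does not involve $\mu$.

\begin{theorem}\label{thm:AS}
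Fix $d\ge2$. As $s\to\infty$, the maximum of $\AS(\cC)$ over circuits of depth at most $d$ and size at most $s$ is $(1+o(1))(\log_2s)^{d-1}$.
\end{theorem}

\begin{remark}[What remains open]
We do not know whether the factor $\ln2$ in Theorem~\ref{thm:main}(c) can be removed when $p_c$ is bounded away from $0$ and $1$. Parity shows that Theorem~\ref{thm:inf} is tight at $p=1/2$. An improvement there would have to use the cancellation between $I_p^+$ and $I_p^-$ in \eqref{eq:russo}. Our constants concern the number of gates at fixed depth. We make no claim about the optimal constants for wires, for formulas, or with parity gates.
\end{remark}

\section{Applications}

\subsection{Parity}

\begin{corollary}\label{cor:parity}
Fix $d\ge2$. The least size of a depth-$d$ circuit for Parity on $n$ bits is $2^{(1+o(1))n^{1/(d-1)}}$. For fixed $\gamma\in[0,1/2)$, a depth-$d$ circuit that errs on at most a $\gamma$ fraction of the inputs has size $s$ with $\log_2s\ge(1-o(1))((1-2\gamma)n)^{1/(d-1)}$.
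\end{corollary}

\begin{proof}
In each direction, such a circuit is sensitive with probability at least $1-2\gamma$. The lower bound therefore follows from the upper bound on $\AS$ in Theorem~\ref{thm:AS}.

The construction is standard \cite{Has}. Take a tree of parities with height $d-1$ and fan-in $m=\lceil n^{1/(d-1)}\rceil$. Write each node and its negation as CNFs or DNFs of its children and their negations, alternating by level. Merging adjacent layers gives depth $d$ and size $n^{O(1)}2^m$.
\end{proof}

\subsection{Random 2-SAT and connectivity}

Suppose that $f$ has a $(p_c,\epsilon,\delta)$-threshold and that a circuit errs with probability at most $\gamma<\delta/2$ at each of $p_\pm$. Then the circuit has a $(p_c,\epsilon,\delta-2\gamma)$-threshold, and Theorem~\ref{thm:main} applies.

For random 2-SAT on $n$ variables, every fixed $\delta<1$ is attained with $p_c=1/(2n)$ and $\epsilon=Cn^{-1/3}$ for some $C=C(\delta)$ \cite{BBCKW}. Hence
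\[
\ln s\ge(1-o(1))\big(\Gamma(\delta-2\gamma)\,n^{1/3}/(2C)\big)^{1/(d-1)}.
\]
The bound in \cite{GMZ} is $\ln s\ge n^{1/(3d+9)-o(1)}$. The better power of $n$ already follows from Remark~\ref{rem:baseline}, and our theorem adds the constant.

For a logarithmic window, the constant fixes the degree of a polynomial lower bound. The graph $G(n,(\ln n+z)/n)$ is connected with probability tending to $\exp(-e^{-z})$ \cite{ER}. Choose $z_-<z_+$ so that these limits are the endpoints of $J_{1/2}$. Then $z_+-z_-=\Gamma(1/2)$. By part (a), a depth-two circuit that decides connectivity with error $o(1)$ at both densities has size at least $n^{1-o(1)}$. The CNF stating that no vertex is isolated does so with $n+1$ gates.

\section{Proof of the lower bounds in Theorem~\ref{thm:main}}

\subsection{Theorem~\ref{thm:inf} implies the lower bounds}

Fix a small $\eta>0$ and a large $s_1=s_1(d,\eta,\delta_0)$. Let $\cC$ have a $(p_c,\epsilon,\delta)$-threshold, and let $s$ be the larger of $s_1$ and its size. Throughout the window, $|p-p_c|=o(\min\{p_c,1-p_c\})$, and so $\kappa(p)=(1+o(1))\kappa(p_c)$. Put $\kappa_*=\kappa(p_c)$ in cases (a) and (b), and $\kappa_*=\kappa(p_c)(\ln2)^{d-1}$ in case (c). Far enough along the sequence, Theorem~\ref{thm:inf} and \eqref{eq:russo} give
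\[
|\mu'(\theta)|\le A\big(\phi(\mu(\theta))+s^{-c}\big),\qquad A=(1+2\eta)(\ln s)^{d-1}/\kappa_*.
\]
The function $\mu$ traverses an interval of length $\delta$, and $J_\delta$ is a superlevel set of $\phi$ of that length. Therefore
\[
A\Delta\ge\int_{J_\delta}\frac{dm}{\phi(m)+s^{-c}}\ge(1-\eta)\Gamma(\delta).
\]
The last step holds for large $s_1$, because $\phi$ is bounded away from zero on $J_{\delta_0}\supseteq J_\delta$. Since $\Lambda\to\infty$, this inequality eventually forces $s>s_1$, so that $s$ is the size of $\cC$. Now use \eqref{eq:Delta} and let $\eta\to0$. \qed

\subsection{Lifetimes and three key lemmas}\label{sec:life}

Fix $p$, a constant $K\ge2$, and a circuit of depth at most $d$ and size at most $s$. Put $L=\ln s$.

If a gate feeds another gate of the same type, replace that wire by wires from the inputs of the lower gate. This preserves size, monotonicity and the function at each gate, and it does not increase depth. So we may assume that gate types alternate. The \emph{normal form} of a gate is its function if it is an AND, and the negation of its function if it is an OR. Let $\cG_j$ be the set of normal forms of the gates of depth at most $j$.

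Call $h$ a \emph{NOR over $\cG$} if $h=\bigwedge_k\neg g_k$, where each \emph{child} $g_k$ is a literal or a member of $\cG$. The members of $\cG_1$ are conjunctions of literals, and each member of $\cG_{j+1}$ is a NOR over $\cG_j$.

A \emph{rate} is a pair $v=(a,b)\in[1/K,K]^2$. We write $v(0)=ap$ and $v(1)=bq$. Given $x$, take independent uniform $U_i\in[0,1]$ and define
\[
T_i=U_i/v(x_i),\qquad R_t=\{i:T_i\le t\},\qquad Q_t=Q(x,R_t).
\]
We call the $T_i$ the \emph{$v$-clocks} of $x$. Each has constant density $v(x_i)$ on $[0,1/K]$.

\begin{definition}
The \emph{lifetime} of $g$ at $x$ is
\[
\ell_g(x,v)=\int_0^{1/K}\P(g\equiv1\text{ on }Q_t\mid x)\,dt.
\]
A family $\cG$ is \emph{$(v,\lambda)$-stable off $B$} if $\ell_g(x,v)\ge1/\lambda$ whenever $g\in\cG$, $g(x)=1$ and $x\notin B$.
\end{definition}

A true literal has lifetime at least $\int_0^{1/K}(1-Kt)\,dt=1/(2K)$. So adding all literals to a family preserves stability when $\lambda\ge2K$.

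Rates pass from one layer to the next by the map
\[
\Psi(a,b)=\big(a\ln(1+b/a),\ b\ln(1+a/b)\big).
\]
Each coordinate of $\Psi$ is increasing in $a$ and in $b$, and lies between $(\ln2)\min\{a,b\}$ and $\max\{a,b\}$.

In the next three lemmas, $0<\eta\le1/10$ and $c>0$ are fixed, and $s$ is large in terms of $d,K,\eta,c$ only. Measure means $\P_p$-measure. The proofs are in Section~\ref{sec:omitted}.

\begin{lemma}[Bottom layer]\label{lem:bottom}
Let $v$ be a rate with $v(0)\le\ln(1/q)$ and $v(1)\le\ln(1/p)$. Then $\cG_1$ is $(v,(1+5\eta)L)$-stable off a set of measure at most $s^{-\eta}$.
\end{lemma}

\begin{lemma}[One more layer]\label{lem:layer}
Let $1\le j<d$ and $\lambda\ge L^j$, and let $v$ and $\Psi(v)$ be rates. Suppose that $\cG\subseteq\cG_j$ is $(v,\lambda)$-stable off a set of measure at most $s^{-c}$. Then any family $\cH$ of at most $s$ NORs over $\cG$ is $(\Psi(v),(1+5\eta)\lambda L)$-stable off a set of measure at most $s^{-\min\{c,\eta\}/3}$.
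\end{lemma}

\begin{lemma}[Output gate]\label{lem:top}
Let $\cG,v,\lambda$ satisfy the hypotheses of Lemma~\ref{lem:layer} with $j=d-1$. Suppose that the normal form $h$ of the output gate is a NOR over $\cG$. With $(a',b')=\Psi(v)$,
\[
a'I_p^-(h)+b'I_p^+(h)\le\lambda\,\phi(\E_ph)+s^{-c/3}.
\]
If $p=1/2$ and $v=(a,a)$, then also $\AS(h)\le2\lambda/a+s^{-c/3}$.
\end{lemma}

\subsection{Proof of Theorems~\ref{thm:inf} and~\ref{thm:AS}}

It suffices to prove Theorem~\ref{thm:inf} with $1+O_d(\eta)$ in place of $1+\eta$, for small $\eta$. We always take $K\ge2^d$, so every pair used below is a rate. Write $\kappa=\kappa(p)$ and $\lambda_j=((1+5\eta)L)^j$.

Let $v_1$ satisfy the hypothesis of Lemma~\ref{lem:bottom} and have both coordinates at least $1$. Put $v_{j+1}=\Psi(v_j)$. By Lemmas~\ref{lem:bottom} and~\ref{lem:layer}, for each $j<d$ the family $\cG_j$ is $(v_j,\lambda_j)$-stable off a set of measure $s^{-\Omega(1)}$. Writing $v_d=(a_d,b_d)$, Lemma~\ref{lem:top} gives
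\begin{equation}\label{eq:master}
\min\{a_d,b_d\}\,I_p(\cC)\le\lambda_{d-1}\phi(\mu)+s^{-\Omega(1)}.
\end{equation}

\emph{General circuits.} Take $K=2^d$ and $v_1=(\kappa,\kappa)$. Then $a_d=b_d=\kappa(\ln2)^{d-1}$, as required.

\emph{Sparse measures.} By negating the inputs we may assume that $p\le\beta_0$. Take $v_1=(1,K)$, which is allowed if $\beta_0\le e^{-K}$. If $(a,b)\to(1,\infty)$ then $\Psi(a,b)\to(\infty,1)$, and vice versa. Hence $\min\{a_d,b_d\}\to1$ as $K\to\infty$. Fix $K$ with $\min\{a_d,b_d\}\ge1-\eta$, and then fix $\beta_0\le e^{-K}$ so small that $\kappa\le1+\eta$. The claim follows from \eqref{eq:master}.

\emph{Monotone circuits.} Split $\cG_j$ into the increasing normal forms $\cG_j^\uparrow$ of AND gates and the decreasing normal forms $\cG_j^\downarrow$ of OR gates. An increasing function is identically $1$ on $Q_t$ exactly when it is $1$ at the lowest point of $Q_t$. So its lifetime under $(a,b)$ does not depend on $a$. Likewise, the lifetime of a decreasing function does not depend on $b$.

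Put $\kappa_1=\kappa$ and $\kappa_{j+1}=K\ln(1+\kappa_j/K)$, and fix $K$ so large that $\kappa_d\ge(1-\eta)\kappa$ for all $\kappa\in[1,2\ln 2]$. We claim that for $j<d$, off sets of measure $s^{-\Omega(1)}$,
\[
\cG_j^\uparrow\text{ is }((K,\kappa_j),\lambda_j)\text{-stable},\qquad
\cG_j^\downarrow\text{ is }((\kappa_j,K),\lambda_j)\text{-stable}.
\]
For $j=1$, apply Lemma~\ref{lem:bottom} to $(\kappa,\kappa)$ and change the irrelevant coordinate to $K$. For the inductive step, the members of $\cG_{j+1}^\uparrow$ are NORs over $\cG_j^\downarrow$, and the second coordinate of $\Psi(\kappa_j,K)$ is $\kappa_{j+1}$. Apply Lemma~\ref{lem:layer} and change the first coordinate to $K$. The decreasing case is symmetric.

At the output, either $h$ is increasing and $I_p^-(h)=0$, or $h$ is decreasing and $I_p^+(h)=0$. In both cases Lemma~\ref{lem:top} gives $\kappa_dI_p(\cC)\le\lambda_{d-1}\phi(\mu)+s^{-\Omega(1)}$. This proves Theorem~\ref{thm:inf}.

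\emph{Average sensitivity.} At $p=1/2$, the choice made for general circuits gives $v_{d-1}=(a,a)$ with $a=2(\ln2)^{d-1}$. The second part of Lemma~\ref{lem:top} yields
\[
\AS(\cC)\le(1+5\eta)^{d-1}(\log_2s)^{d-1}+o(1).
\]
The Parity circuits constructed in the proof of Corollary~\ref{cor:parity} attain this bound up to a factor $1+o(1)$ as $\eta\to0$. This proves Theorem~\ref{thm:AS}. \qed

\section{Proof of the upper bounds in Theorem~\ref{thm:main}}

It suffices to construct monotone circuits. Passing from $\cC(x)$ to $\neg\cC(\neg x)$ preserves monotonicity, size, $\Delta$ and the jump, and it reflects the window about $1/2$. So we may assume that $p_c\le1/2$. Fix $\eta>0$ and put
\[
L=(1+\eta)\Lambda,\qquad M=\lceil L^{4d}e^L\rceil,\qquad D=(1+\eta)^{d-1}\Gamma(\delta).
\]
By \eqref{eq:Delta}, $L^{d-1}\Delta/\kappa(p_c)\to D$. We build a random circuit with $d-1$ layers of $M$ NOR gates and one NOR gate on top. Let $Z_j$ count the gates of layer $j$ that output $1$.

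The gates of layer $1$ read disjoint blocks of $w=\lceil L/\ln(1/q_-)\rceil$ variables, where $q_\pm=1-p_\pm$. Under $\P_{p_\pm}$, the count $Z_1$ is binomial with mean $m_1^\pm=Mq_\pm^w$.

For $1\le j\le d-2$, wire each gate of layer $j+1$ to each gate of layer $j$ independently with probability $1-\exp(-L/m_j^-)$. Given the input and the lower layers, $Z_{j+1}$ is binomial with $M$ trials and success probability $\exp(-LZ_j/m_j^-)$. Accordingly, define
\[
m_{j+1}^\pm=M\exp(-Lm_j^\pm/m_j^-),\qquad D_j=\ln(m_j^+/m_j^-).
\]
Since $d(\ln q)/d\theta=-p$, we have
\[
|D_1|=(1+o(1))\,wp_c\Delta=(1+o(1))\,L\Delta/\kappa(p_c).
\]
Moreover $D_{j+1}=-L(e^{D_j}-1)$. By induction, $|D_j|=(1+o(1))DL^{j+1-d}$ for $j\le d-1$. Every $m_j^-$ is $\Theta(L^{4d})$, and therefore so is every $m_j^+$.

We claim that under $\P_{p_\pm}$, with probability $1-o(1)$ over the input and the wiring,
\[
Z_j=m_j^\pm\big(1+O(L^{j-2d})\big)\qquad(1\le j\le d-1).
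\]
By Chebyshev's inequality, a binomial variable with mean $\Theta(L^{4d})$ has relative error at most $L^{1-2d}$ with probability $1-O(L^{-2})$. This proves the claim for $j=1$. If it holds for $j$, the conditional mean of $Z_{j+1}$ is $m_{j+1}^\pm\exp(O(L^{j+1-2d}))$, and the same estimate gives the claim for $j+1$.

Recall that $J_\delta=[\xi,\xi+\delta]$. Wire the output gate to each gate of layer $d-1$ independently with probability $1-e^{-\gamma}$, where $\gamma=\ln(1/\xi)/\max\{m_{d-1}^+,m_{d-1}^-\}$. Given $Z_{d-1}$, it outputs $1$ with probability $e^{-\gamma Z_{d-1}}$. Averaged over the wiring, the acceptance probabilities at the two ends of the window thus tend to $\xi$ and $\xi^{\exp(-D)}$. Since $D>\Gamma(\delta)$, the latter exceeds $\xi+\delta$. So, far enough along the sequence, some fixed wiring has a jump of at least $\delta$.

By De Morgan's laws, this layered NOR circuit or its negation is a monotone circuit of depth $d$. Its size is $(d-1)M+1=e^{(1+o(1))L}$. Let $\eta\to0$. \qed

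\section{Omitted Proofs}\label{sec:omitted}

The proofs below use three auxiliary lemmas, which are stated and proved in Section~\ref{sec:aux}.

\begin{proof}[Proof of Lemma~\ref{lem:bottom}]
Let $B$ be the union of the sets $g^{-1}(1)$ over those $g\in\cG_1$ with $\E_pg<s^{-1-\eta}$. Then $\P_p(B)\le s^{-\eta}$. Any other $g\in\cG_1$ is a conjunction of $k_0$ negative and $k_1$ positive literals on distinct variables, and
\[
r:=k_0v(0)+k_1v(1)\le k_0\ln(1/q)+k_1\ln(1/p)\le(1+\eta)L.
\]
Bernoulli's inequality gives $1-ty\ge(1-tK)^{y/K}$ for $0\le y\le K$ and $t\le1/K$. So if $g(x)=1$, then
\[
\ell_g(x,v)\ge\int_0^{1/K}(1-tK)^{r/K}\,dt=\frac1{r+K}\ge\frac1{(1+5\eta)L}.\qedhere
\]
\end{proof}

The other two key lemmas share one estimate. Let $\cG$ be $(v,\lambda)$-stable off $B$, with $\lambda\ge2K$. Let $h$ be a NOR over $\cG$, and suppose that $v'=(a',b')=\Psi(v)$ is a rate. Say that $i\notin R$ is \emph{regular} for $(x,R)$ if $h\equiv1$ on $Q(x,R)$, and $Q(x^{\oplus i},R)$ contains a point $y\notin B$ with $h(y)=0$. Put
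\[
W_h(x,R)=\sum_{i\text{ regular for }(x,R)}v'(x_i).
\]
In particular, $W_h(x,R)=0$ unless $h\equiv1$ on $Q(x,R)$.

\begin{lemma}\label{lem:weight}
Let $x\sim\P_p$, and define $R_t$ and $Q_t$ by the $v'$-clocks of $x$. For $0\le t<1/K$,
\[
\E\Big[\one\{h\equiv1\text{ on }Q_t\}\exp\big((1-Kt)\,W_h(x,R_t)/\lambda\big)\Big]\le1.
\]
\end{lemma}

\begin{proof}
Condition on $R_t=R$, and let $V=[N]\setminus R$. The bits $x_V$ are independent, with a common bias $\bar p$ given by
\[
\frac{\bar p}{1-\bar p}=\omega\,\frac pq,\qquad\omega=\frac{1-tv'(1)}{1-tv'(0)}\in\big[1-Kt,(1-Kt)^{-1}\big].
\]
Both the set $A=\{x_V:h\equiv1\text{ on }Q(x,R)\}$ and the weight $W_h(x,R)$ involve only $x_V$. We apply Lemma~\ref{lem:coding} to $A$, using fresh clocks on $V$ with $r_0=v(0)$ and $r_1=v(1)$. Let $S_u$ be the set of coordinates that these clocks have freed by time $u$.

In the notation of that lemma, $\pi_1/\pi_0=\omega b/a$. Since $\ln(1+\vartheta y)\ge\vartheta\ln(1+y)$ for $\vartheta\in[0,1]$ and $y\ge0$,
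\begin{equation}\label{eq:cost}
\begin{aligned}
r_0\ln(1/\pi_0)&=ap\ln(1+\omega b/a)\ge(1-Kt)\,v'(0),\\
r_1\ln(1/\pi_1)&=bq\ln(1+a/(\omega b))\ge(1-Kt)\,v'(1).
\end{aligned}
\end{equation}

Now let $i$ be regular, witnessed by $y\notin B$, and choose a child $g$ of $h$ with $g(y)=1$. On $V\setminus\{i\}$ the points $y$ and $x$ agree. So the fresh clocks on this set can be extended to a full set of $v$-clocks of $y$. Let $\tilde R_u\supseteq S_u\setminus\{i\}$ be the set that these have freed by time $u$.

Suppose that $g\equiv1$ on $Q(y,\tilde R_u)$. Every $z\in Q(x_V^{\oplus i},S_u\setminus\{i\})$ satisfies $(z,y_R)\in Q(y,\tilde R_u)$. Hence $h(z,y_R)=0$, and $z\notin A$. Taking probabilities and integrating over $u$ gives
\begin{equation}\label{eq:rho}
\rho_i(x_V)\ge\ell_g(y,v)\ge1/\lambda\qquad\text{for every regular }i.
\end{equation}
Insert \eqref{eq:cost} and \eqref{eq:rho} into \eqref{eq:coding2}, and average over $R$.
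\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Let $B$ be the exceptional set of $\cG$. Let $x\sim\P_p$, and use its $v'$-clocks, where $v'=(a',b')=\Psi(v)$. Put
\[
t_1=\frac1{\eta\lambda L}=O(L^{-j-1}),\qquad\bar\lambda=\frac{\lambda}{1-Kt_1},\qquad M=(1+\eta)\bar\lambda L.
\]
For $h\in\cH$ with $h(x)=1$, let $\tau_h$ be the first time $t$ at which $h\not\equiv1$ on $Q_t$. If $\tau_h$ is finite, then almost surely $\tau_h=T_i$ for exactly one $i$. We say that $h$ \emph{dies regularly} if this $i$ is regular for $(x,R_{\tau_h}\setminus\{i\})$, and \emph{irregularly} otherwise.

\emph{Step 1: regular deaths.} Fix $x$ with $h(x)=1$. The event that $i$ is regular for $(x,R_t\setminus\{i\})$ is independent of $T_i$. Moreover $\P(i\notin R_t\mid x)\ge1-Kt_1$ for $t\le t_1$. Therefore
\begin{align}
\P(h\text{ dies regularly by }t_1\mid x)
&=\sum_i\int_0^{t_1}v'(x_i)\,\P\big(i\text{ is regular for }(x,R_t\setminus\{i\})\mid x\big)\,dt\notag\\
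&\le\frac1{1-Kt_1}\int_0^{t_1}\E[W_h(x,R_t)\mid x]\,dt\notag\\
&\le\frac{M\,m_h(x)}{1-Kt_1}+2e_h(x),\label{eq:regular}
\end{align}
where
\[
m_h(x)=\int_0^{t_1}\P(\tau_h>t\mid x)\,dt,\qquad e_h(x)=\int_0^{t_1}\E[(W_h(x,R_t)-M)_+\mid x]\,dt.
\]
The last line of \eqref{eq:regular} uses that $W_h(x,R_t)=0$ when $\tau_h\le t$. Note that $e_h(x)$ is defined for every $x$.

We have $(W-M)_+\le\bar\lambda e^{(W-M)/\bar\lambda}$. So Lemma~\ref{lem:weight} gives $\E(W_h(x,R_t)-M)_+\le\bar\lambda s^{-1-\eta}$ for $t\le t_1$. As $t_1\bar\lambda\le1$ and $|\cH|\le s$,
\begin{equation}\label{eq:err1}
\E\sum_{h\in\cH}e_h(x)\le s^{-\eta}.
\end{equation}

\emph{Step 2: irregular deaths.} Let $\mathcal E$ be the event that some $h\in\cH$ with $h(x)=1$ dies irregularly by time $t_1$. Apply Lemma~\ref{lem:switch} to the gates of depth at most $j$, with $w=\lceil3\log_2s\rceil$ and $k=\lceil4L/\ln L\rceil$. Here $5Kt_1w(10w)^{j-1}=O(1/L)$, and the $k$th power of this quantity is at most $s^{-3}$. So, except with probability $2s^{-2}$, every child of every $h\in\cH$ has a decision tree of depth at most $k$ on $Q_{t_1}$. The same then holds on $Q_t$ for all $t\le t_1$.

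Suppose that this is the case, and that $h$ dies irregularly at time $\tau\le t_1$. Then $h$ has a zero in $Q_\tau$, and all its zeros in $Q_\tau$ lie in $B$. Some child of $h$ takes the value $1$ on $Q_\tau$. An accepting leaf of its decision tree is a subcube of $Q_\tau$ of codimension at most $k$. On this subcube $h=0$, so the subcube is contained in $B$.

Let $\nu_t$ be the probability of $B$ when the free bits of $Q_t$ are drawn independently with bias $b'/(a'+b')$. This bias and its complement are at least $1/(2K^2)$. Since $k=o(L)$,
\[
\nu_\tau\ge(2K^2)^{-k}\ge s^{-c/2}.
\]

Condition on $R_{t_1}$, on the clocks in $R_{t_1}$, and on the bits outside $R_{t_1}$. By Lemma~\ref{lem:cond}, the bits in $R_{t_1}$ are independent with bias $b'/(a'+b')$. Reveal them in decreasing order of their clocks. The successive conditional probabilities of the event $x\in B$ are exactly the values taken by $\nu_t$ for $t\le t_1$. They form a nonnegative martingale. Doob's maximal inequality, averaged over the conditioning, gives
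\[
\P\big(\max_{t\le t_1}\nu_t\ge s^{-c/2}\big)\le s^{c/2}\,\P_p(B)\le s^{-c/2}.
\]
Consequently
\begin{equation}\label{eq:err2}
\P(\mathcal E)\le2s^{-2}+s^{-c/2}.
\end{equation}

\emph{Step 3: conclusion.} Let $B'$ be the set of $x$ with $\P(\mathcal E\mid x)+2\sum_he_h(x)>\eta$. By \eqref{eq:err1}, \eqref{eq:err2} and Markov's inequality, $\P_p(B')\le s^{-\min\{c,\eta\}/3}$. Let $x\notin B'$ and $h(x)=1$. By \eqref{eq:regular},
\[
\P(\tau_h\le t_1\mid x)\le\frac{M\,m_h(x)}{1-Kt_1}+\eta.
\]
If $\P(\tau_h>t_1\mid x)\ge\eta$, then $m_h(x)\ge\eta t_1=1/(\lambda L)$. Otherwise the last display gives
\[
m_h(x)\ge\frac{(1-2\eta)(1-Kt_1)^2}{(1+\eta)\lambda L}\ge\frac1{(1+5\eta)\lambda L}.
\]
Since $\ell_h(x,v')\ge m_h(x)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:top}]
Let $B$ be the exceptional set of $\cG$, and put $\mu=\E_ph$. Let $u$ be the rate $(1,1)$, so that $u(0)=p$ and $u(1)=q$. Define
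\[
\sigma(y)=\sum_{i:\,h(y^{\oplus i})\ne h(y)}u(y_i).
\]

We first show that $B$ contributes little. For an integer $w\ge1$, apply Lemma~\ref{lem:switch} with rate $u$, $j=d$, $k=w$ and $t=(10w)^{-d}/K$. It shows that $h$ has decision-tree depth at least $w$ on $Q_t$ with probability at most $2s2^{-w}$.

Given $x$, the number of sensitive coordinates in $R_t$ is a sum of independent indicators with mean $t\sigma(x)$. If this mean is at least $8w$, then by Chebyshev's inequality the number is at least $w$ with probability at least $1/2$. Decision-tree depth is at least sensitivity, so
\[
\P_p\big(\sigma\ge8Kw(10w)^d\big)\le4s2^{-w}\qquad(w\ge1).
\]
Hence $\E_p\sigma^2=O(L^{2d+2})$.

Since $\P_p(x)u(x_i)=\P_p(x^{\oplus i})u(1-x_i)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bad}
\E_p\sum_iu(x_i)\,\one\{h(x)=1,\ h(x^{\oplus i})=0,\ x^{\oplus i}\in B\}\le\E_p[\one_B\,\sigma]=O(L^{d+1}s^{-c/2}).
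\end{equation}

With $v'=\Psi(v)$, the definitions give
\[
a'I_p^-(h)+b'I_p^+(h)=\E_p\sum_iv'(x_i)\,\one\{h(x)=1,\ h(x^{\oplus i})=0\}.
\]
The terms with $x^{\oplus i}\in B$ contribute at most $s^{-c/3}$, by \eqref{eq:bad} and $v'\le Ku$. The other terms sum to $W_h(x,\emptyset)$. Lemma~\ref{lem:weight} with $t=0$ says that $\E_p[h\,e^{W_h/\lambda}]\le1$. Jensen's inequality, conditionally on $h=1$, gives $\E_p[hW_h]\le\lambda\mu\ln(1/\mu)$. This proves the first claim.

For the second claim we use integrality, as in \cite{Am11}. Apply Lemma~\ref{lem:coding} to $A=h^{-1}(1)$, with $\bar p=1/2$ and $r_0=r_1=a/2$. Let $F$ be the number of forced coordinates. Then $\E[h\,2^F]\le1$. Since $2^F\ge2F$ for all integers $F\ge0$, we get $\E[hF]\le1/2$.

By \eqref{eq:rho} with $R=\emptyset$, each regular coordinate is forced with probability at least $a/(2\lambda)$. So the expected number of regular coordinates is at most $\lambda/a$. Finally, $\AS(h)$ is twice the expected number of $i$ with $h(x)=1$ and $h(x^{\oplus i})=0$. Those that are not regular are controlled by \eqref{eq:bad}.
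\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

In the first two lemmas, $V$ is a finite set, $x\sim\P_{\bar p}$ on $\{0,1\}^V$, and $r_0,r_1\in(0,K]$. The clocks are $T_i=U_i/r_{x_i}$, with $U_i$ independent and uniform on $[0,1]$. We put $S_t=\{i:T_i\le t\}$ and
\[
\pi_1=\frac{\bar p\,r_1}{\bar p\,r_1+(1-\bar p)r_0},\qquad\pi_0=1-\pi_1.
\]
For the $v$-clocks of $x\sim\P_p$ with $v=(a,b)$, this gives $\pi_1=b/(a+b)$.

\begin{lemma}\label{lem:cond}
Let $t\le1/K$. Given $S_t$, the clocks in $S_t$ and the bits outside $S_t$, the bits in $S_t$ are independent with bias $\pi_1$.
\end{lemma}

\begin{proof}
The pairs $(x_i,T_i)$ are independent. On $[0,1/K]$, the joint density of such a pair is $\bar p\,r_1$ when $x_i=1$ and $(1-\bar p)r_0$ when $x_i=0$. Neither value depends on the time.
\end{proof}

\begin{lemma}[Weighted coding lemma, after \cite{PPZ}]\label{lem:coding}
Let $A\subseteq\{0,1\}^V$. For $x\in A$, call $i$ \emph{forced} if $T_i\le1/K$ and $Q(x^{\oplus i},S_{T_i}\setminus\{i\})\cap A=\emptyset$. Then
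\begin{equation}\label{eq:coding1}
\E\Big[\one_A(x)\prod_{i\text{ forced}}\pi_{x_i}^{-1}\Big]\le1.
\end{equation}
Moreover $\P(i\text{ is forced}\mid x)=r_{x_i}\rho_i(x)$, where
\[
\rho_i(x)=\int_0^{1/K}\P\big(Q(x^{\oplus i},S_t\setminus\{i\})\cap A=\emptyset\mid x\big)\,dt,
\]
and
\begin{equation}\label{eq:coding2}
\E\Big[\one_A(x)\exp\Big(\sum_ir_{x_i}\ln(1/\pi_{x_i})\,\rho_i(x)\Big)\Big]\le1.
\end{equation}
\end{lemma}

\begin{proof}
Condition on $S=S_{1/K}$, on the clocks in $S$ and on the bits outside $S$. Generate the bits in $S$ in decreasing order of their clocks, as follows. If exactly one value of the current bit can be extended to a point of $A$, choose that value. Otherwise draw the bit from $\pi$.

A point $x\in A$ that is consistent with the conditioning is produced with probability $\prod\pi_{x_i}$, where the product runs over the unforced $i\in S$. These probabilities sum to at most $1$. By Lemma~\ref{lem:cond}, their sum is the conditional expectation of the quantity in \eqref{eq:coding1}. This proves \eqref{eq:coding1}.

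The formula for $\P(i\text{ is forced}\mid x)$ follows by conditioning on $T_i$. Jensen's inequality over the clocks, for each fixed $x$, turns \eqref{eq:coding1} into \eqref{eq:coding2}.
\end{proof}

We use H\aa stad's switching lemma \cite{Has} in the following form; see \cite[Section~4.4]{OD}. Let $F$ be a CNF or DNF of width at most $w$. Leave each variable free independently with probability $r$, and fix the others uniformly. Then the restriction of $F$ has decision-tree depth at least $k$ with probability at most $(5rw)^k$.

\begin{lemma}\label{lem:switch}
Consider a circuit with at most $s$ gates, each of depth at most $j$. Let $x\sim\P_p$, and define $Q_t$ by the $v$-clocks of $x$, for any rate $v$. Let $w,k\ge1$ be integers, and suppose that $r:=Kt(10w)^{j-1}\le1$. The probability that some gate has decision-tree depth at least $k$ on $Q_t$ is at most $s2^{-w}+s(5rw)^k$.
\end{lemma}

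\begin{proof}
With $u(0)=p$ and $u(1)=q$, put $R'=\{i:U_i\le Kt\,u(x_i)\}$ and $R''=\{i:U_i\le u(x_i)\}$. Then $R_t\subseteq R'\subseteq R''$. Restriction does not increase decision-tree depth, so it suffices to consider $Q(x,R')$.

Given $R''$ and the bits outside it, the bits in $R''$ are uniform. Independently of them, $R'$ contains each element of $R''$ with probability $Kt$. Thus $Q(x,R')$ is a standard random restriction of $Q(x,R'')$ with parameter $Kt$. Perform it in $j-1$ stages with parameter $1/(10w)$, followed by one stage with parameter $r$.

Suppose that before stage $m$ all gates of depth less than $m$ have decision trees of depth at most $w$. Then each gate of depth at most $m$ is a CNF or DNF of width at most $w$. If $m<j$, a gate of depth $m$ fails to have such a decision tree after stage $m$ with probability at most $2^{-w}$. Each gate is considered once, so these failures have total probability at most $s2^{-w}$. If none occurs, the switching lemma applies to every gate at the last stage and gives the term $s(5rw)^k$.
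\end{proof}

\end{document}
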